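\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb{R}}}
\newcommand\A{{\mathcal{A}}}
\newcommand\F{{\mathcal{F}}}
\newcommand\Rey{{\mathrm{Re}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Steady plane flows past an obstacle]
{Steady plane flows past an obstacle\\ in an explicit range of Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stationary Navier--Stokes system is studied outside a plane obstacle, with
the no-slip condition and a prescribed speed $U>0$ at infinity. We construct
approximate solutions which can lose the condition at infinity only by sending
a Dirichlet integral of at least $16\pi U^2$ to infinity. This gives existence
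without symmetry and without a perturbation argument, in an explicit range of
Reynolds numbers: up to $57$ for a flat plate, up to $2.6$ for a circular
cylinder, and up to $0.4$ for every connected obstacle.
\end{abstract}

\maketitle

\section{Introduction}

The steady motion of a viscous incompressible fluid past a long cylinder with
cross-section $K$ is described by the system
\begin{equation}\label{NS}
\begin{split}
-\nu\Delta u+u\cdot\nabla u+\nabla p&=0,\qquad x\in\Omega=\R^2\setminus K,\\
\nabla\cdot u&=0,\\
u|_{K}&=0,
\end{split}
\end{equation}
together with the condition
\begin{equation}\label{inf}
u(x)\to Ue_1\qquad\text{uniformly as }|x|\to\infty.
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, $\nu>0$ is the viscosity and
$U>0$ is the speed of the stream. The set $K$ is compact and $\Omega$ is
connected. The Reynolds number is
\[
\Rey=\frac{U\operatorname{diam}K}{\nu}.
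\]
A \emph{$D$-solution} is a solution of \eqref{NS} which is smooth in $\Omega$
and has $\nabla u\in L^2(\Omega)$.

Leray \cite{L33} obtained $D$-solutions as limits of flows in large discs. In
the plane, a bound on the Dirichlet integral does not control the velocity at
infinity, and he could not verify \eqref{inf}. The solvability of
\eqref{NS}--\eqref{inf} is one of the problems on Yudovich's list \cite{Y03}.
It is known for $\Rey$ below a threshold which depends on the obstacle
\cite{FS67,KR22}. That threshold comes from unspecified constants in a
small-data argument, and we know of no numerical value for it, even for a disc.
Our main result is the following.

\begin{theorem}\label{th:main}
System \eqref{NS} has a $D$-solution satisfying \eqref{inf} in each of the
following cases:
\begin{itemize}
\item $K$ is a segment parallel to $e_1$, and $\Rey\le 57$;
\item $K$ is a solid ellipse with axes in the ratio $10:1$, the longer one
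parallel to $e_1$, and $\Rey\le 18$;
\item $K$ is a disc, and $\Rey\le 2.6$;
\item $K$ is any connected set with more than one point, in any position, and
$\Rey\le 0.4$.
\end{itemize}
\end{theorem}

We do not solve the problem for all Reynolds numbers, and that question remains
open. What we prove for all Reynolds numbers and all Lipschitz obstacles is an
alternative, see Theorem~\ref{th:alt} and Remark~\ref{rem:all}. The $D$-solution
that we construct either satisfies \eqref{inf}, or its drag $\F$ is so large
that
\begin{equation}\label{alt0}
U\F\ \ge\ \nu\int_\Omega|\nabla u|^2+16\pi\nu U^2 .
\end{equation}
Theorem~\ref{th:main} follows because \eqref{alt0} is impossible in the stated
ranges.

Let us recall the earlier work; a detailed account is in
\cite[Chapter~XII]{G11}. Finn and Smith \cite{FS67} solved
\eqref{NS}--\eqref{inf} for small $\Rey$ by a contraction argument based on the
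Oseen system. Gilbarg and Weinberger \cite{GW78} and Amick \cite{A88} began the
study of general $D$-solutions at infinity. Korobkov, Pileckas and Russo
\cite{KPR19,KPR20} completed it by proving that every $D$-solution converges
uniformly to \emph{some} constant vector. Korobkov and Ren \cite{KR22}
identified this vector for Leray's solutions when $\Rey$ is small. They rescaled
the approximate solutions to an Euler flow and compared the error at infinity
with the Dirichlet integral lost in the limit. The underlying estimates for
circular means of the velocity were developed in \cite{GKR23,KZ26}, and an
energy criterion for \eqref{inf} is given in \cite{E26}. The rescaling and the
use of the lost Dirichlet integral in our proof come from \cite{KR22}. The new
point is that this loss cannot be small unless the error is zero, and that its
minimal size is bounded below by a large explicit constant.

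The proof is organized as follows. We approximate \eqref{NS} by adding a weak
friction $R^{-2}(u-Ue_1)$ in the region $|x|>R$. No artificial wall is
introduced, so the rescaled limits are Euler flows in the whole plane. We then
argue by contradiction. If \eqref{inf} fails in the limit $R\to\infty$, the
mean velocity on circles must change at large radii.
Proposition~\ref{prop:neck} shows that such a change cannot be spread over many
scales, and so one of the rescaled limits is not constant.
Proposition~\ref{prop:euler} shows that the vorticity of this Euler flow is
carried by a bounded set on which the mean velocity is zero. A sharp inequality
for the Cauchy transform of a set then gives the constant $16\pi$. In the last
section we bound the drag with explicit test fields.

\subsection*{Notations}
We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and
$x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$. The vorticity is
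$\omega=\partial_1u_2-\partial_2u_1$. A function $\phi\in H^1_{\rm loc}(\R^2)$
\emph{vanishes on $K$} if, for all $\eta\in C_c^\infty(\R^2)$, the product
$\eta\phi$ is the extension by zero of an element of $H^1_0(\Omega)$. This is
the meaning of the boundary condition in \eqref{NS}. If $u$ is divergence-free
in $\R^2$ and $\nabla u\in L^2$, then $\|\omega\|_2=\|\nabla u\|_2$ and
$u=\nabla^\perp\psi$ with $\psi\in H^2_{\rm loc}$.

The circle $|x|=r$ is denoted by $S_r$, and $\bar g(r)$ is the mean of $g$ on
$S_r$. We put $\A(r)=\{r<|x|<4r\}$ and
\[
d_u(r)=\|\nabla u\|_{L^2(\A(r))},\qquad
a_u(r)=\frac1r\min_{b\in\R^2}\|u-b\|_{L^2(\A(r))}.
\]
The Poincar\'e inequality gives $a_u\le Cd_u$. The letter $C$ stands for
constants which do not depend on the radii or on the index of a sequence.

\section{Analysis of the damped system}

We start with two facts which do not involve the equations. For a bounded
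measurable set $E\subset\mathbb C$, let
\[
F_E(z)=\frac1{2\pi}\int_E\frac{dA(\zeta)}{z-\zeta}.
\]
This function is continuous. It equals $(\partial_1-i\partial_2)(N*1_E)$, where
$N(x)=\frac1{2\pi}\log|x|$.

\begin{proposition}\label{prop:cauchy}
For every bounded measurable set $E$ and every unit vector $e$,
\begin{equation}\label{cauchy}
\int_E\bigl(e\cdot\nabla N*1_E\bigr)^2\le\frac{|E|^2}{16\pi}.
\end{equation}
Equality holds for discs.
\end{proposition}

\begin{proof}
We use the Ahlfors--Beurling inequality \cite{AB50},
\begin{equation}\label{AB}
|F_E(z)|^2\le\frac{|E|}{4\pi}\qquad\text{for all }z .
\end{equation}
Fix $t>0$ and suppose that $B=\{z\in E:|F_E(z)|>t\}$ has positive measure. The
function $N*1_B$ is of class $C^1$, tends to $+\infty$ at infinity and is
harmonic outside $\overline B$. Hence it attains its minimum at a point
$z_0\in\overline B$, and $F_B(z_0)=0$. Applying \eqref{AB} to $E\setminus B$, we
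get
\[
t^2\le|F_E(z_0)|^2=|F_{E\setminus B}(z_0)|^2\le\frac{|E|-|B|}{4\pi}.
\]
Thus $|\{z\in E:|F_E|>t\}|\le(|E|-4\pi t^2)_+$ for all $t>0$. Integration with
respect to $t^2$ gives
\[
\int_E|F_E|^2\le\frac{|E|^2}{8\pi}.
\]
Next we symmetrize the triple integral $\int_EF_E^2$, in the manner of Melnikov
\cite{M95}. It converges absolutely, and the sum of
$(z-\zeta)^{-1}(z-\xi)^{-1}$ over the cyclic permutations of $(z,\zeta,\xi)$ is
zero. Therefore $\int_EF_E^2=0$, so the left-hand side of \eqref{cauchy} equals
$\frac12\int_E|F_E|^2$. For a disc centered at the origin,
$\nabla N*1_E=x/2$ in $E$, which gives equality.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $u=\nabla^\perp\psi$ in $\R^2$, with $\|\nabla u\|_2^2\le M$.
\begin{itemize}
\item[(i)] If $r\le r'\le4r$, then
$|\bar u(r')-\bar u(r)|\le C(M)\,a_u(r)^{1/2}$.
\item[(ii)] For each $m>0$ there is $\varepsilon=\varepsilon(m,M)>0$ with the
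following property. If $a_u\le\varepsilon$ and $|\bar u|\ge m$ on an interval
$[r_1,r_2)$, then there are continuous paths $x_\pm(r)\in S_r$ such that
\[
\pm\bigl(\psi(x_\pm(r))-\bar\psi(r_1)\bigr)\ge\frac{mr}2,\qquad r_1\le r<r_2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Rescale to $r=1$, and let $b$ be the mean of $u$ on $\A(1)$. The function
$\bar u-b$ has norm at most $Ca_u(1)$ in $L^2(1,4)$ and at most $C(M)$ in
$H^1(1,4)$. Interpolation gives $|\bar u-b|\le Ca_u(1)^{1/2}$, hence (i).

Since $\nabla\psi=-u^\perp$, there is a constant $c$ such that
$\psi+b^\perp\cdot x-c$ has norm at most $Ca_u(1)$ in $H^1(\A(1))$ and at most
$C(M)$ in $H^2(\A(1))$. So it is bounded by $Ca_u(1)^{1/2}$. Scaling back and
summing over dyadic radii, we obtain
\begin{equation}\label{affine}
\bigl|\psi(x)-\bar\psi(r_1)+\bar u(|x|)^\perp\cdot x\bigr|
\le C\varepsilon^{1/2}|x|,\qquad r_1\le|x|<r_2 .
\end{equation}
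It remains to take $x_\pm(r)=\mp r\,\bar u(r)^\perp/|\bar u(r)|$.
\end{proof}

\subsection{A priori estimates for the damped system}

We call a divergence-free field $A\in H^1(\R^2)^2$ \emph{admissible with
constants $(\alpha,\beta)$} if $e_1-A$ vanishes on $K$, if
$|A(x)|\le C(1+|x|)^{-2}$, and if
\begin{equation}\label{adm}
\|\nabla A\|_2\le\alpha,\qquad
\bigl\||A|\phi\bigr\|_2\le\beta\|\nabla\phi\|_2
\quad\text{for all }\phi\in C_c^\infty(\Omega).
\end{equation}
We always assume $A\not\equiv0$. By truncation and logarithmic cut-offs, the
second inequality extends to all $\phi$ which vanish on $K$ and have
$\nabla\phi\in L^2$. Together with the Poincar\'e inequality, it yields for such
$\phi$
\begin{equation}\label{growth}
\int_{|x|<r}|\phi|^2\le Cr^2\log(2+r)\,\|\nabla\phi\|_2^2,\qquad r\ge1 .
\end{equation}
For a divergence-free field $u$ which vanishes on $K$ and has $\nabla u\in L^2$,
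we set
\[
\F(u)=-\nu\int\nabla u:\nabla A-\int\omega\,u^\perp\cdot A .
\]
If $u$ is a $D$-solution and $K$ is smooth, an integration by parts shows that
$\F(u)$ is the drag exerted on $K$. By \eqref{adm},
\begin{equation}\label{drag}
\F(u)\le\nu\alpha\|\nabla u\|_2+\beta\|\nabla u\|_2^2 .
\end{equation}

Taking $\nu/U$ and $U$ as the units of length and speed, we reduce to
$\nu=U=1$. This leaves $\alpha$ unchanged and replaces $\beta$ by $U\beta/\nu$.
We use these units in all the proofs of this section.

Let $\mathbf V$ be the space of divergence-free fields in $H^1(\R^2)^2$ which
vanish on $K$. For large $R$, put $\sigma_R=R^{-2}1_{\{|x|>R\}}$. We look for
$u=e_1-A+w$, with $w\in\mathbf V$, such that
\begin{equation}\label{damp}
\int\nabla u:\nabla\varphi+\int(u\cdot\nabla u)\cdot\varphi
+\int\sigma_R(u-e_1)\cdot\varphi=0\qquad\text{for all }\varphi\in\mathbf V .
\end{equation}
Such a field is a smooth solution of \eqref{NS} in $\Omega\cap\{|x|<R\}$.

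\begin{proposition}\label{prop:damp}
Assume that $A$ is admissible with $\beta<1$. Then there are radii
$R_n\to\infty$, solutions $u_n$ of \eqref{damp} with $R=R_n$, and a constant $M$
such that
\begin{equation}\label{bound}
\|\nabla u_n\|_2^2+\int\sigma_{R_n}|u_n-e_1|^2\le M .
\end{equation}
Moreover, $u_n$ converges weakly in $H^1_{\rm loc}(\R^2)$ to a $D$-solution $u$,
and
\begin{equation}\label{limsup}
\limsup_{n\to\infty}\|\nabla u_n\|_2^2\le\F(u).
\end{equation}
\end{proposition}

\begin{proof}
Write $v=u-e_1=w-A$ and take $\varphi=w=v+A$ in \eqref{damp}. We have
$\int(u\cdot\nabla v)\cdot v=0$ and
$u\cdot\nabla u=\omega u^\perp+\frac12\nabla|u|^2$. Hence the left-hand side of
\eqref{damp} equals
\[
\|\nabla u\|_2^2+\int\sigma_R|v|^2-\F(u)+\int\sigma_Rv\cdot A .
\]
By \eqref{drag} and the decay of $A$, this is at least
\[
(1-\beta)\|\nabla u\|_2^2-\alpha\|\nabla u\|_2
+\frac12\int\sigma_R|v|^2-CR^{-4}.
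\]
For fixed $R$, the quantity $\|\nabla v\|_2^2+\int\sigma_R|v|^2$ is equivalent
to the square of the $H^1$-norm. Brouwer's theorem therefore solves the Galerkin
approximations of \eqref{damp}, and local compactness allows us to pass to the
limit. The resulting solution satisfies \eqref{bound}, with $M$ independent of
$R$, and also
\[
\|\nabla u\|_2^2\le\F(u)+CR^{-4}.
\]
By \eqref{growth}, a sequence $u_n$ of these solutions converges weakly in
$H^1_{\rm loc}$ to a $D$-solution $u$. The same estimate and the decay of $A$
show that $|A|(u_n-u)\to0$ in $L^2(\R^2)$. Thus $\F(u_n)\to\F(u)$, which proves
\eqref{limsup}.
\end{proof}

\subsection{A lower bound for Euler flows in the whole plane}

\begin{proposition}\label{prop:euler}
Let $v\in H^1_{\rm loc}(\R^2)^2$, with $\nabla v\in L^2$, be a distributional
solution of
\[
v\cdot\nabla v+\nabla q=0,\qquad\nabla\cdot v=0\qquad\text{in }\R^2 .
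\]
Assume that $0<m\le|\bar v(r)|\le2$ for $r\ge1$. If $v$ is not constant, then
\[
\|\nabla v\|_2^2\ge16\pi m^2 .
\]
\end{proposition}

\begin{proof}
Write $v=\nabla^\perp\psi$, let $\omega$ be the vorticity of $v$, and put
$\Phi=q+\frac12|v|^2$. Then $\nabla\Phi=-\omega v^\perp$, and
$\Phi\in W^{1,s}_{\rm loc}$ for all $s<2$. We use precise representatives, and
we rely on two known results.

First, the equation $\Delta q_0=2\det\nabla v$ has a continuous solution which
tends to zero at infinity and has $\nabla q_0\in L^2$, see \cite{CLMS93}. The
difference $q-q_0$ is harmonic, and the mean of $|\nabla(q-q_0)|$ over $\A(r)$
tends to zero as $r\to\infty$. So we may take $q=q_0$.

Second, we use the Morse--Sard theorem for $W^{2,1}$-functions and the Bernoulli
law for Sobolev solutions, see \cite{BKK13} and \cite[Sections 2 and 3]{KPR15}.
For almost every $c$, the set $\{\psi=c\}$ is a locally finite disjoint union of
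$C^1$-curves, each of which is closed or unbounded. Along each curve, $v$ is
continuous, tangent and non-zero, and $\Phi$ is constant. We call these curves
\emph{regular streamlines}. By the coarea formula, almost every point where
$v\neq0$ lies on one of them.

\medskip
{\it Step 1. Unbounded streamlines.}
Since $\nabla v\in L^2$, there are radii $\rho_i\to\infty$ such that $v$ is
absolutely continuous on $S_{\rho_i}$ and $\int_{S_{\rho_i}}|\nabla v|\,ds\to0$.
Along a subsequence, $v$ converges uniformly on these circles to a vector $b$
with $|b|\ge m$. Then $\Phi$ converges uniformly on them to
$\Phi_\infty=|b|^2/2$. Consequently, $\Phi=\Phi_\infty$ on every unbounded
regular streamline.

We have $a_v(r)\to0$ as $r\to\infty$. So Lemma~\ref{lem:paths} provides two
paths $x_\pm(r)$, defined for all $r$ larger than some $r_1$.

\medskip
{\it Step 2. Closed streamlines far from the origin.}
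Fix $0<\eta<m^2/6$. Choose $\rho=\rho_i>r_1$ so large that
$|\Phi-\Phi_\infty|\le\eta$ on $S_\rho$ and that, in $G=\{|x|>\rho\}$,
\[
|q|\le\eta,\qquad\int_G|\nabla v|^2\le\eta .
\]
Let $\gamma\subset G$ be a closed regular streamline. It does not surround the
origin, because it cannot meet both paths $x_\pm$. So it bounds a domain
$G_\gamma\subset G$. The field $v$ has winding number $\pm1$ along $\gamma$, and
the degree formula gives
\[
\pi\min_\gamma|v|^2\le\int_{G_\gamma}|\det\nabla v|\le\frac\eta2 .
\]
Hence $\Phi\le2\eta$ on $\gamma$. The same bound holds at the points of $G$
where $v=0$. Every other regular streamline which meets $G$ is unbounded or
meets $S_\rho$, and $|\Phi-\Phi_\infty|\le\eta$ on it. Thus, almost everywhere
in $G$,
\[
\Phi\le2\eta\qquad\text{or}\qquad\Phi\ge\Phi_\infty-\eta>2\eta .
\]
As $\Phi\in W^{1,1}_{\rm loc}$ and $G$ is connected, one of these inequalities
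holds almost everywhere in $G$. The first would give $|v|^2\le6\eta<m^2$, which
is false. So the second holds. In particular, almost every point of $G$ lies on
a regular streamline which is unbounded or meets $S_\rho$.

\medskip
{\it Step 3. The set $E=\{\Phi\ne\Phi_\infty\}$ is essentially bounded.}
Let $I=\psi(S_\rho)$, which is a bounded interval. By \eqref{affine},
$\bar\psi(r)=o(r)$. Hence the functions
$\theta\mapsto\psi(\rho_ie_r)/\rho_i$, where $e_r=(\cos\theta,\sin\theta)$,
converge in $C^1$ to $-b^\perp\cdot e_r$. We can therefore fix
$\rho'=\rho_i>\rho$ with two properties. Each $c\in I$ is attained by $\psi$ at
exactly two points of $S_{\rho'}$, and
\[
\psi(x_-(r))<c<\psi(x_+(r))\qquad\text{for all }c\in I,\ r\ge\rho' .
\]
The two points separate $x_-(\rho')$ from $x_+(\rho')$ on the circle.

Suppose that a closed regular streamline meets both $S_\rho$ and
$\{|x|>\rho'\}$. Its level $c$ belongs to $I$, and it contains an arc which
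joins these two points outside $S_{\rho'}$. Such an arc crosses one of the paths
$x_\pm$, which is impossible. By Steps 1 and 2, we conclude that
$\Phi=\Phi_\infty$ almost everywhere in $\{|x|>\rho'\}$.

\medskip
{\it Step 4.}
We have $\omega v=0$ almost everywhere outside $E$, and $\nabla v=0$ almost
everywhere on $\{v=0\}$. So $\omega$ vanishes outside $E$, and
\[
v=b+\nabla^\perp N*\omega .
\]
Since $v$ is not constant, $|E|>0$.

If $h$ is a bounded $C^1$-function with bounded derivative and
$h(\Phi_\infty)=0$, then $h(\Phi)v$ is divergence-free and has compact support.
Hence its integral is zero. Letting $h$ tend to the indicator function of
$\R\setminus\{\Phi_\infty\}$, we obtain $\int_Ev=0$. Let $e$ be a unit vector
orthogonal to $b$. By Fubini's theorem and Proposition~\ref{prop:cauchy},
\[
|b|\,|E|=\Bigl|\int_E e\cdot\nabla N*\omega\Bigr|
=\Bigl|\int_E\omega\;e\cdot\nabla N*1_E\Bigr|
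\le\|\omega\|_2\,\frac{|E|}{\sqrt{16\pi}} .
\]
This proves the proposition, because $\|\omega\|_2=\|\nabla v\|_2$.
\end{proof}

\begin{remark}
We do not claim that $16\pi\approx50.3$ is optimal among Euler flows. It is
optimal up to a factor less than two. Indeed, the Lamb--Chaplygin dipole with
unit speed has $\|\nabla v\|_2^2=2\pi j^2\approx92.2$, where $j$ is the first
positive zero of the Bessel function $J_1$.
\end{remark}

\subsection{The mean velocity in long annuli}

The next statement says that the mean velocity does not drift across any number
of scales, provided that the flow is nearly uniform at each of them. The
Dirichlet integral is not assumed to be small.

\begin{proposition}\label{prop:neck}
Let $u_n$ be divergence-free fields in $\R^2$ with $\|\nabla u_n\|_2^2\le M$.
Assume that $u_n$ is a smooth solution of
$-\Delta u+u\cdot\nabla u+\nabla p=0$ in $\{\rho_n<|x|<R_n\}$, where
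$\rho_n\to\infty$. Assume also that $\frac12\le|\bar u_n|\le2$ on
$[\rho_n,R_n]$ and that
\[
\varepsilon_n:=\sup_{\rho_n\le r\le R_n}a_{u_n}(r)\to0 .
\]
Then $\bar u_n(R_n)-\bar u_n(\rho_n)\to0$.
\end{proposition}

\begin{proof}
We omit the index $n$ when possible. Choose $L=L_n\to\infty$ such that
$\varepsilon_n^{1/2}\log L\to0$. By Lemma~\ref{lem:paths}(i), the oscillation of
$\bar u$ tends to zero on every subinterval of $[\rho,R]$ whose endpoints have
ratio at most $L^4$. We may therefore assume that $R>L^4\rho$. It is then enough
to compare $\bar u(s_0)$ with $\bar u(t)$ for some radii
\[
s_0\in[L\rho,L^2\rho],\qquad t\in[R/L^2,R/L].
\]
Put $a_j=a_u(2^j)$, $d_j=d_u(2^j)$ and
$\mathcal J=\{j:\ L\rho/2\le2^j\le R/L\}$. The bound on $\bar u$ and the
Poincar\'e--Sobolev inequality give
\begin{equation}\label{Lp}
\|u\|_{L^2(\A(r))}\le Cr,\qquad\|u\|_{L^4(\A(r))}\le Cr^{1/2},
\qquad\rho\le r\le R .
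\end{equation}

\medskip
{\it Step 1. We prove that $\sum_{j\in\mathcal J}a_j^2\to0$.}
Let $\delta_j=\sup_{i\in\mathbb Z}2^{-|i-j|/4}d_i$. Then
$\sum_j\delta_j^2\le CM$, so it suffices to show that
\[
\sup_{j\in\mathcal J}\frac{a_j}{\delta_j}\to0 .
\]
If this is false, there are $j=j_n\in\mathcal J$ with $a_j\ge c\,\delta_j>0$,
along a subsequence. Let $b_n$ be the mean of $u_n$ on $\A(2^j)$, and set
\[
w_n(x)=\frac{u_n(2^jx)-b_n}{\delta_j}.
\]
Then $d_{w_n}(2^i)\le2^{|i|/4}$ for all $i$, and $w_n$ has mean zero on
$\A(1)$. After extraction, $w_n\to w$ weakly in
$H^1_{\rm loc}(\R^2\setminus\{0\})$, and $a_w(1)\ge c$. Since
$\varepsilon_n\to0$, we may also assume that $u_n(2^j\cdot)$ converges in
$L^2_{\rm loc}(\R^2\setminus\{0\})$ to a constant $b\ne0$. On annuli exhausting
$\R^2\setminus\{0\}$, we have
\[
-2^{-j}\Delta w_n+u_n(2^j\cdot)\cdot\nabla w_n+\nabla\pi_n=0
\]
for suitable functions $\pi_n$. Thus $\zeta=\operatorname{curl}w$ satisfies
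$b\cdot\nabla\zeta=0$ away from the origin, so it depends only on
$b^\perp\cdot x$. If $\zeta\not\equiv0$, then $\int_{\A(r)}\zeta^2\ge c'r$ for
large $r$, whereas $d_w(r)^2\le Cr^{1/2}$. Hence $\zeta=0$.

It follows that $w_1-iw_2$ is holomorphic in $\mathbb C\setminus\{0\}$. Its
derivative is $O(|z|^{-5/4})$ at zero and $O(|z|^{-3/4})$ at infinity. The only
Laurent term compatible with both bounds is $z^{-1}$, and it cannot occur in the
derivative of a single-valued function. So $w$ is constant, which contradicts
$a_w(1)\ge c$.

\medskip
{\it Step 2. The gradient of the vorticity.}
Let $L\rho/2\le r\le R/L$. Take a cut-off function $\eta$ which equals $1$ on
$\A(r)$, is supported in $\{r/2<|x|<8r\}$ and satisfies
$|\nabla^k\eta|\le Cr^{-k}$ for $k=1,2$. Multiply
$\Delta\omega=u\cdot\nabla\omega$ by $\eta^4\omega$ and put
$X=\|\nabla(\eta^2\omega)\|_2$. From \eqref{Lp} and Ladyzhenskaya's inequality,
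\[
X^2\le\frac C{r^2}+\frac Cr\int\eta^3\omega^2|u|
\le\frac C{r^2}+\frac C{r^{1/2}}\|\omega\|_2\|\eta^2\omega\|_4
\le\frac C{r^2}+\frac{CX^{1/2}}{r^{1/2}} .
\]
Hence $X\le Cr^{-1/3}$, and
\begin{equation}\label{gradom}
\int_{\A(r)}(1+|u|)\,|\nabla\omega|\le Cr^{2/3}.
\end{equation}

\medskip
{\it Step 3. The head pressure.}
The function $\Phi=p+\frac12|u|^2$ satisfies
\begin{equation}\label{head}
\nabla\Phi=-\omega u^\perp+\nabla^\perp\omega .
\end{equation}
Its oscillation on $S_r$ is at most $\ell(r)=\int_{S_r}|\nabla\Phi|\,ds$. Let
$\lambda\ge2$ and $[r,\lambda r]\subset[L\rho,R/L]$. By \eqref{Lp},
\eqref{gradom} and the Cauchy--Schwarz inequality,
\[
\int_r^{\lambda r}\ell(r')\,\frac{dr'}{r'}
\le C\sum_{r/2\le2^j\le\lambda r}\bigl(d_j+2^{-j/3}\bigr)
\le C(\log\lambda)^{1/2}.
\]
So $[r,\lambda r]$ contains a radius at which $\ell\le C(\log\lambda)^{-1/2}$.
We choose $s_0$ and $t$ in this way, with $\lambda=L$. As long as
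$s_i^{4/3}<t$, we choose
\[
s_{i+1}\in[s_i^{7/6},s_i^{4/3}]\qquad\text{with}\qquad
\ell(s_{i+1})\le C(\log s_i)^{-1/2}.
\]
When this stops, we add $t$ as the last term of the sequence.

Let $s<s'\le s^{4/3}$ be two consecutive terms, and write $u=\nabla^\perp\psi$.
For large $n$, Lemma~\ref{lem:paths}(ii) applies with $m=\frac12$ and $r_1=s$.
If $|c-\bar\psi(s)|<s/4$, then every closed curve which winds around the annulus
$\{s\le|x|\le s'\}$ meets both paths $x_\pm$, and so it meets $\{\psi=c\}$. For
almost every such $c$, the level set therefore contains a smooth arc joining
$S_s$ to $S_{s'}$. By \eqref{head}, the variation of $\Phi$ along this arc is at
most the integral of $|\nabla\omega|$ over it. We average over $c$, using the
coarea formula and \eqref{gradom}:
\[
|\bar\Phi(s')-\bar\Phi(s)|
\le\ell(s)+\ell(s')+\frac2s\int_{s<|x|<s'}|u|\,|\nabla\omega|
\le\ell(s)+\ell(s')+Cs^{-1/9}.
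\]
The numbers $\log s_i$ grow geometrically, except possibly at the last step.
Summing over the sequence, we get
\begin{equation}\label{headconst}
|\bar\Phi(t)-\bar\Phi(s_0)|\le C(\log L)^{-1/2}+C(\log s_0)^{-1/2}\to0 .
\end{equation}

\medskip
{\it Step 4.}
We use the identities for circular means which go back to \cite{GW78}. Let
$e_\theta=e_r^\perp$. Since $u$ is divergence-free,
$\partial_ru=\omega e_\theta+r^{-1}\partial_\theta u^\perp$. Averaging this
relation and the two polar components of \eqref{head}, we find
\[
\bar u'=\overline{\omega e_\theta},\qquad
\bar\Phi'=\overline{\omega\,u\cdot e_\theta},\qquad
\bar\omega'=\overline{\omega\,u\cdot e_r}.
\]
If $\vartheta(r)$ is a continuous argument of $\bar u(r)$, these identities give
\[
\tfrac12\bigl(|\bar u|^2\bigr)'
=\bar\Phi'-\overline{\omega(u-\bar u)\cdot e_\theta},\qquad
|\bar u|^2\vartheta'=\bar\omega'-\overline{\omega(u-\bar u)\cdot e_r}.
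\]
By Step 1 and \eqref{gradom},
\[
\int_{s_0}^t\overline{|\omega|\,|u-\bar u|}\,dr
\le C\sum_{j\in\mathcal J}d_ja_j\to0,\qquad
\int_{s_0}^t|\bar\omega'|\,dr\le Cs_0^{-1/3}\to0 .
\]
Together with \eqref{headconst} and $|\bar u|\ge\frac12$, this shows that the
increments of $|\bar u|$ and of $\vartheta$ between $s_0$ and $t$ tend to zero.
\end{proof}

\subsection{Existence of solutions in the exterior domain}

We state the result of this section in the original units.

\begin{theorem}\label{th:alt}
Let $A$ be admissible with constants $(\alpha,\beta)$, and let $U\beta<\nu$.
Then system \eqref{NS} has a $D$-solution $u$ which satisfies either
\eqref{inf} or
\begin{equation}\label{alt}
U\F(u)\ge\nu\|\nabla u\|_2^2+16\pi\nu U^2 .
\end{equation}
In particular, $u$ satisfies \eqref{inf} if
\begin{equation}\label{crit}
\frac{\alpha^2}{64\pi}+\frac{U\beta}\nu<1 .
\end{equation}
\end{theorem}

\begin{proof}
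Let $\nu=U=1$, and take $u_n$ and $u$ from Proposition~\ref{prop:damp}. By
\cite{KPR19,KPR20}, the $D$-solution $u$ converges uniformly at infinity to a
constant vector $u_0$. Assume that $u_0\ne e_1$, and fix
$0<\delta<\min\{\frac12,|u_0-e_1|\}$.

\medskip
{\it Step 1. Choice of a scale.}
For $r\ge R_n$, estimate \eqref{bound} gives
\[
|\bar u_n(r)-e_1|^2\le2\int_r^\infty|\bar u_n-e_1|\,|\bar u_n'|\,dr'
\le\frac{MR_n}{\pi r}.
\]
So there is $\Lambda>1$, independent of $n$, such that
$|\bar u_n-e_1|\le\delta/2$ on $[\Lambda R_n,\infty)$. For large $n$, let
$\rho_n$ be the largest radius at which $|\bar u_n-e_1|=\delta$. It exists and
tends to infinity, because $\bar u_n(r)\to\bar u(r)$ for each fixed $r$.

Suppose that the supremum of $a_{u_n}$ over $[\rho_n,\Lambda R_n]$ tends to
zero. We apply Proposition~\ref{prop:neck} on $[\rho_n,R_n]$, when
$\rho_n<R_n$, and Lemma~\ref{lem:paths}(i) on the rest of the interval. This
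gives $\bar u_n(\Lambda R_n)-\bar u_n(\rho_n)\to0$, although this difference has
length at least $\delta/2$. Hence, along a subsequence, there are radii
\[
\lambda_n\in[\rho_n,\Lambda R_n]\qquad\text{with}\qquad
a_{u_n}(\lambda_n)\ge c>0 .
\]

\medskip
{\it Step 2. The rescaled limit.}
The fields $v_n(x)=u_n(\lambda_nx)$ satisfy $\|\nabla v_n\|_2^2\le M$, and
$|\bar v_n(r)-e_1|\le\delta$ for $r\ge1$. After extraction, they converge weakly
in $H^1_{\rm loc}(\R^2)$ to a field $v$ with the same bounds. We have
$a_v(1)\ge c$, so $v$ is not constant.

Let $\zeta\in C_c^\infty(\R^2)$ be constant near the origin, and take
$\varphi=(\nabla^\perp\zeta)(\cdot/\lambda_n)$ in \eqref{damp}. After rescaling,
the viscous term carries the factor $1/\lambda_n$. The friction term carries a
factor at most $\lambda_n/R_n^2\le\Lambda/R_n$. Therefore
\[
\int(v\cdot\nabla v)\cdot\nabla^\perp\zeta=0 .
\]
Any test function can be modified in a small disc around the origin so as to
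become constant near the origin, while its gradient stays bounded. Since
$v\cdot\nabla v\in L^1_{\rm loc}$, the identity extends to all
$\zeta\in C_c^\infty(\R^2)$. Thus $v$ solves the Euler equations in $\R^2$, and
Proposition~\ref{prop:euler} gives
\[
\|\nabla v\|_2^2\ge16\pi(1-\delta)^2 .
\]

\medskip
{\it Step 3.}
For fixed $r,\epsilon>0$ and large $n$, the sets $\{|x|<r\}$ and
$\{|x|>\epsilon\lambda_n\}$ are disjoint. By lower semicontinuity and
\eqref{limsup},
\[
\F(u)\ge\int_{|x|<r}|\nabla u|^2+\int_{|x|>\epsilon}|\nabla v|^2 .
\]
We let $r\to\infty$ and $\epsilon\to0$, and then $\delta\to0$. This proves
\eqref{alt}.

Finally, \eqref{alt} and \eqref{drag} imply
\[
16\pi\le\alpha\|\nabla u\|_2-(1-\beta)\|\nabla u\|_2^2
\le\frac{\alpha^2}{4(1-\beta)},
\]
which is excluded by \eqref{crit}.
\end{proof}

\begin{remark}\label{rem:all}
If $\Omega$ is a Lipschitz domain, then Hopf's cut-off function and Hardy's
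inequality give admissible fields with arbitrarily small $\beta$, see
\cite[Section III.6]{G11}. So the alternative in Theorem~\ref{th:alt} holds at
every Reynolds number, and our solution satisfies \eqref{inf} whenever its drag
is less than $16\pi\nu U$. For comparison, the computed drag of a circular
cylinder at $\Rey=40$ is about $30\nu U$, see \cite{F80}. This suggests that the
ranges in Theorem~\ref{th:main} are limited by the estimate \eqref{drag} more
than by the constant $16\pi$. The computation plays no role in our proofs.
\end{remark}

\section{Conclusion}

It remains to construct admissible fields which satisfy \eqref{crit}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
{\it Step 1. A field adapted to an ellipse.}
Let $K$ be the solid ellipse with semi-axes $1$ and $b\in[0,1]$, directed along
$e_1$ and $e_2$. For $b=0$ it is a segment. In all cases $\Rey=2U/\nu$. We use
the conformal coordinates $s>0$, $\theta\in\R/2\pi\mathbb Z$ in $\Omega$ given
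by
\[
x=(a_s\cos\theta,\ b_s\sin\theta),\qquad
a_s=\cosh s+b\sinh s,\qquad b_s=b\cosh s+\sinh s .
\]
Their Jacobian is $J=a_s^2\sin^2\theta+b_s^2\cos^2\theta$. For $k>1$, set
\[
f(s)=Pe^{-s}-Qe^{-ks},\qquad P=\frac{1+kb}{k-1},\qquad Q=\frac{1+b}{k-1}.
\]
We define $\chi=x_2$ in $K$, $\chi=f(s)\sin\theta$ in $\Omega$, and
$A=-\nabla^\perp\chi$.

We have $f(0)=b$ and $f'(0)=1$, so $f(s)-b_s$ vanishes to second order at
$s=0$. Since $J\ge\sin^2\theta+s^2\cos^2\theta$, it follows that
$|A-e_1|\le Cs$ for small $s$. Thus $\chi\in C^1(\R^2)$, also when $b=0$. At
infinity, $|A|\le C|x|^{-2}$. The distribution $\Delta\chi$ is zero in the
interior of $K$ and has no part on $\partial K$. In $\Omega$,
\[
\Delta\chi=-(k+1)(1+b)\,e^{-ks}\,\frac{\sin\theta}{J}.
\]
We use the relations
\[
\int_0^{2\pi}\frac{\sin^2\theta}J\,d\theta=\frac{2\pi}{a_s(a_s+b_s)},\qquad
a_s+b_s=(1+b)e^s,\qquad a_s\ge e^{bs},
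\]
the last of which follows from the convexity of the exponential. They give
\begin{equation}\label{alpha}
\|\nabla A\|_2^2=\|\Delta\chi\|_2^2\le\alpha^2
:=\frac{2\pi(k+1)^2(1+b)}{2k+1+b}.
\end{equation}
Hence $A\in H^1(\R^2)^2$. The field $e_1-A$ is continuous and equals zero on
$K$, so it vanishes on $K$ in our sense.

Next, $|A|^2J=f'^2\sin^2\theta+f^2\cos^2\theta\le W(s)$, where
\[
W(s)=P^2e^{-2s}+k^2Q^2e^{-2ks}.
\]
Consider the inequality $\int_0^\infty W\phi^2\le\beta^2\int_0^\infty\phi'^2$
for functions with $\phi(0)=0$. Its best constant $\beta^2$ is the norm of the
operator with kernel $\sqrt{W(s)}\min(s,s')\sqrt{W(s')}$, and this is at most
the Hilbert--Schmidt norm. Since
\[
\int_0^\infty\!\!\int_0^\infty\min(s,s')^2e^{-\lambda s-\mu s'}\,ds\,ds'
=\frac2{\lambda\mu(\lambda+\mu)^2},
\]
the inequality holds with
\begin{equation}\label{beta}
\beta^4=\frac{P^4+Q^4}{32}+\frac{kP^2Q^2}{4(k+1)^2}.
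\end{equation}
We apply it for each $\theta$ and use the conformal invariance of the Dirichlet
integral. This shows that $A$ is admissible with the constants \eqref{alpha} and
\eqref{beta}.

\medskip
{\it Step 2. The first three cases.}
Condition \eqref{crit} now reads
\[
\Rey<\frac2\beta\Bigl(1-\frac{\alpha^2}{64\pi}\Bigr).
\]
This gives an explicit range for every $b\in[0,1]$. In particular, we obtain the
following values.
\[
\begin{array}{c|c|c|c|c|c|c}
b&k&P&Q&1-\alpha^2/64\pi&\beta&\text{sufficient range}\\ \hline
0&31&1/30&1/30&31/63&<0.0172&\Rey\le57\\
1/10&15&5/28&11/140&223/311&<0.078&\Rey\le18\\
1&7&4/3&1/3&3/4&<0.57&\Rey\le2.6
\end{array}
\]

\medskip
{\it Step 3. An arbitrary connected obstacle.}
Let $\operatorname{diam}K=1$, so that $\Rey=U/\nu$. Place the origin at an
endpoint of a diameter of $K$. Then $K$ lies in the closed unit disc, and it
meets every circle $S_r$ with $r\le1$. We take the field $A$ of Step 1 with
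$b=1$ and $k=7$. It equals $e_1$ on the closed unit disc, and $\alpha^2=16\pi$.

We use the coordinates $s=\log|x|\in\R$ and $\theta$. For $s>0$, both $|f|$ and
$|f'|$ are at most $\frac43e^{-s}$. Hence $|A|^2dx\le W(s)\,ds\,d\theta$, where
now $W=e^{2s}$ for $s<0$ and $W=\frac{16}9e^{-2s}$ for $s>0$.

Let $\phi\in C_c^\infty(\Omega)$. It has a zero on each circle with $s<0$, so on
these circles $\int\phi_\theta^2\,d\theta\ge\frac14\int\phi^2\,d\theta$.
Therefore
\[
\|\nabla\phi\|_2^2\ge\int_0^{2\pi}T(\theta)\,d\theta,\qquad
T(\theta)=\int_{\R}\phi_s^2\,ds+\frac14\int_{-\infty}^0\phi^2\,ds .
\]
For $s\le0$,
\[
\phi(s,\theta)^2\le2\int_{-\infty}^s|\phi\phi_s|\,ds'
\le2\int_{-\infty}^0\Bigl(\phi_s^2+\frac14\phi^2\Bigr)ds' .
\]
Combining this with the Cauchy--Schwarz inequality on $(0,s)$, we get
$\phi(s,\theta)^2\le(2+s_+)T(\theta)$ for all $s$. So $A$ is admissible with
\[
\beta^2=\int_\R(2+s_+)W(s)\,ds=1+\frac{20}9=\frac{29}9 .
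\]
Condition \eqref{crit} becomes $\Rey<9/(4\sqrt{29})$, and the right-hand side is
larger than $0.4$. Theorem~\ref{th:alt} now gives the result in all four cases.
\end{proof}

\end{document}
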